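\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ind}{ind}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Topological rigidity of baby Tricorns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

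\begin{abstract}
Every hyperbolic component of odd period of the Tricorn is the base of a baby Tricorn. We prove that two baby Tricorns admit a homeomorphism taking center to center only if they differ by one of the six symmetries of the Tricorn. The homeomorphism need not extend to the plane or respect the dynamics, and it is enough that it sends one point of the base to a hyperbolic parameter. This settles a conjecture of Hubbard, Schleicher, and Inou for pointed baby Tricorns, and reduces its unpointed form to density of hyperbolicity. We also prove, with no hypothesis, that the straightening map between any two non-symmetric baby Tricorns is discontinuous, as conjectured by Inou and Mukherjee.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{M92,M00a}, Milnor observed that parameter spaces of real rational maps contain small pictures of the \emph{Tricorn}
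$$\cT=\{c\in\C:\ f_c(z)=\overline{z}^2+c\ \text{ has a connected Julia set}\}.$$
Such pictures have since been studied for antipode-preserving cubic maps and for real Newton maps \cite{BBM,LM}, and they occur in $\cT$ itself. Baby Mandelbrot sets are all homeomorphic to one another \cite{DH}. It is a basic question whether anything of this universality survives in real slices.

Let $H$ be a hyperbolic component of $\cT$ of odd period $k\geq1$, with center $c_H$. The \emph{baby Tricorn} $\cT(H)$ consists of those $c\in\cT$ such that any two rational dynamical rays that land together for $f_{c_H}$ also land together for $f_c$. It is compact, and for $c\in\cT(H)$ the map $f_c^{\circ k}$ has an antiholomorphic quadratic-like restriction with connected Julia set around $0$. Straightening this restriction defines a map $\chi_H:\cT(H)\to\cT$, unique up to multiplication by a power of $\omega=e^{2\pi i/3}$ \cite{In,IM1}. This map is a bijection (Lemma~\ref{bijective}). For the period one component $\Delta$, we have $\cT(\Delta)=\cT$. The maps $c\mapsto\omega c$ and $c\mapsto\overline{c}$ generate a group of six symmetries of $\cT$, and we call two components \emph{symmetric} if they lie in one orbit of this group.

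Hubbard and Schleicher suggested that most baby Tricorns might not be homeomorphic to each other \cite[\S1]{HS}. Inou conjectured that two of them are homeomorphic only if they are symmetric \cite[Conjecture~1.2]{In}. The strongest result so far is due to Inou and Mukherjee \cite{IM1}, who proved that $\chi_H$ is discontinuous whenever $k>1$. Their obstruction is that the umbilical cord of an odd period component lands only if the component meets an axis of symmetry. It cannot distinguish two baby Tricorns that avoid these axes, and they left it as a conjecture that $\chi_{\wt H}^{-1}\circ\chi_H$ is never a homeomorphism for non-symmetric $H$ and $\wt H$. Other known topological distinctions between Tricorn components, such as the visibility of Lodge and Mukherjee \cite{LM} and the accessibility studied by Inou and Kawahira \cite{IKa}, also take only finitely many values.

Our main theorem says that the topology of a baby Tricorn determines its position.

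\begin{theorem}[Topological Rigidity of Baby Tricorns]\label{main}
Let $H$ and $\wt H$ be hyperbolic components of odd period. Suppose that there is a homeomorphism $\Phi:\cT(H)\to\cT(\wt H)$ that sends at least one point of $H$ to a hyperbolic parameter. Then $H$ and $\wt H$ are symmetric.
\end{theorem}

\begin{corollary}
The pointed spaces $(\cT(H),c_H)$ and $(\cT(\wt H),c_{\wt H})$ are homeomorphic if and only if $H$ and $\wt H$ are symmetric. If hyperbolic parameters are dense in the interior of $\cT$, then the same holds without base points.
\end{corollary}

We have not been able to remove the hypothesis on $\Phi$. Since $\Phi(H)$ is open, a homeomorphism violating it would produce an open set of non-hyperbolic parameters. For straightening maps no hypothesis is needed, and we obtain the conjecture of Inou and Mukherjee for the Tricorn.

\begin{theorem}[Baby Tricorns are Dynamically Distinct]\label{main_2}
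If $H$ and $\wt H$ are not symmetric, then $\chi_{\wt H}^{-1}\circ\chi_H:\cT(H)\to\cT(\wt H)$ is discontinuous at infinitely many points of $\partial H$.
\end{theorem}

Our starting point is a remark in \cite{HS}: a homeomorphism has to match the Ecalle heights of whatever accumulates on a parabolic arc. We apply it to the satellites of a period $2k$ component that bifurcates from $H$. In a suitable double limit, the heights along their boundaries are the boundary values of a harmonic function. This function determines the second parabolic renormalization of a particular map on $\partial H$, and we recover the parabolic germ of that map from a singularity of the second renormalization. A theorem of Inou and Mukherjee \cite{IM2} then recovers the parameter. To treat an arbitrary homeomorphism, we must also show that it preserves internal angles. This is not automatic, as the homeomorphisms between limbs of the Mandelbrot set in \cite{BF} illustrate, and our argument uses the odd period components of $\cT$.

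The paper has two parts. Part~\ref{part_one} is mainly analytic. Section~\ref{sec_back} collects background material, and Section~\ref{sec_limbs} divides a baby Tricorn into limbs. In Section~\ref{sec_horn}, we study two successive parabolic renormalizations. In Section~\ref{sec_shape}, we relate them to the satellites and prove Theorem~\ref{main_2}. Part~\ref{part_two} is topological. Section~\ref{sec_rotation} describes rotation numbers in topological terms, and Section~\ref{sec_proof} contains the proof of Theorem~\ref{main}.

\part{Satellite components and straightening maps}\label{part_one}

In this part, we show that $H$ is determined by the way in which certain satellite components accumulate on $\partial H$.

\section{Background}\label{sec_back}

An \emph{interior component} of a planar set is a component of its interior. By invariance of domain, a homeomorphism between planar sets preserves interior components. We call a parameter \emph{odd parabolic} if it has a parabolic cycle of odd period. We will use the following known facts.

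\begin{enumerate}
\item[(T1)] $\cT$ is a full continuum \cite{Na}. For $c\notin\overline\Delta$, the map $f_c$ has exactly two fixed points, both repelling, and one cycle of period two. For $c\in\overline\Delta$, it has no cycle of period two \cite{CHRS}.

\item[(T2)] If $H$ has odd period $k$, then $\partial H$ is a Jordan curve made of three cusps (double parabolic parameters) and three arcs of simple parabolic parameters. Along each arc, the index of the parabolic fixed points of $f_c^{\circ2k}$ is a real-analytic function that tends to $+\infty$ at both ends. Exactly three other hyperbolic components $W$ have boundary points on $\partial H$. They have period $2k$, and are said to \emph{bifurcate} from $H$. The three sets $\partial H\cap\partial W$ are disjoint closed arcs. Each contains one cusp, which is interior to $\overline H\cup\overline W$, and the index is at least $1$ at its other points. Every odd parabolic parameter lies on such a curve $\partial H$. See \cite[\S3]{HS}, \cite{MNS}, and \cite[\S2.2]{IM1}.

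\item[(T3)] A Misiurewicz parameter whose critical value is the landing point of two rays is a cut point of $\cT$. So is a parameter with a parabolic cycle of even period and multiplier different from $1$. Such a parameter is the root of a satellite component, which it separates from $\Delta$. In both cases the separation is given by two parameter rays. There are countably many parameters of either kind. Those of the second kind are dense in the boundary of every even period component that does not bifurcate from an odd period one. See \cite{MNS} and \cite[\S2]{LLMM}.

\item[(T4)] (Yoccoz inequality \cite{Hu}.) If a repelling fixed point of a degree $d$ polynomial with connected Julia set has combinatorial rotation number $p/q$, then a logarithm of its multiplier lies in a closed disk of radius $(\log d)/q$ tangent to $i\R$ at $2\pi ip/q$.
\end{enumerate}

Let us fix $H$ of odd period $k$, and write $X=\cT(H)$ and $\chi=\chi_H$. A hyperbolic component that meets $X$ is contained in $X$. If $H_2$ has odd period and $\overline{H_2}$ meets $X$, then $\cT(H_2)\subset X$. Moreover, $\chi^{-1}(\overline\Delta)=\overline H$ (see \cite[\S\S5--6]{IM1}).

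\begin{lemma}\label{bijective}
The map $\chi:X\to\cT$ is a bijection.
\end{lemma}
\begin{proof}
Let $k>1$. The quartic polynomial $P_0=f_{c_H}^{\circ2}$ is primitive, and $\chi$ is a restriction of the Inou--Kiwi straightening map of $P_0$; see \cite{IKi} and \cite[\S\S4--5 and Appendix]{In}. By Shen and Wang \cite{SW}, the latter map is a bijection from the monic centered quartics with connected Julia set whose rational lamination contains that of $P_0$ onto the connectedness locus of its mapping scheme. This scheme has one vertex for the critical point $0$, and one for each of the other two critical points.

Given $a\in\cT$, put $z^2+\overline a$ at the first vertex and $z^2+a$ at the other two. Two critical points of the corresponding quartic have the same image, so it has the form $f_b\circ f_{b'}$. The map $f_{b'}$ semiconjugates it to $f_{b'}\circ f_b$ and multiplies angles by $-2$, which preserves the lamination of $P_0$. Hence $f_{b'}\circ f_b$ lies in the same locus. Its straightening is obtained by interchanging and conjugating the two constants, so it is unchanged. By injectivity $b=b'$, and $\chi(b)=a$.
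\end{proof}

Although $\chi$ is discontinuous, it transports a good deal of topology. Let us call $c,c'\in\cT$ \emph{equivalent} if $f_c$ and $f_{c'}$ are conjugate by a quasiconformal map that is conformal on the basin of infinity and tangent to the identity at $\infty$. Scaling the Beltrami coefficient shows that equivalence classes are connected. A union of classes is called \emph{saturated}.

\begin{lemma}[Saturated Sets]\label{saturated}
A saturated set $A\subset\cT$ is closed (respectively open) in $\cT$ if and only if $\chi^{-1}(A)$ is closed (respectively open) in $X$. Consequently, $X$ is a continuum. The preimages of the cut points in \textup{(T3)} are cut points of $X$, and those of the second kind separate their satellites from $H$.
\end{lemma}
\begin{proof}
The map $\chi$ takes classes onto classes (compare \cite[Lemma~9.2]{IKi}). If $c_n\to c$ in $X$, then every limit point of $\chi(c_n)$ is equivalent to $\chi(c)$ \cite[\S II.7]{DH}. As $X$ and $\cT$ are compact, the first claim follows. A partition of a saturated set into two relatively open sets is saturated, because classes are connected. The parameters in (T3) form a countable saturated set, so each of them is a class. This gives the remaining claims.
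\end{proof}

\section{Limbs of a baby Tricorn}\label{sec_limbs}

Let $\cM$ be the Mandelbrot set. For rational $r\in(0,1)$, let $\cM_r$ be the closed limb of its main cardioid at angle $r$. A \emph{tip} of $\cM$ is the landing point of a parameter ray at a non-zero dyadic angle. Equivalently, it is a parameter whose critical orbit hits the non-separating fixed point.

We first work in $\cT$. For $c\in\cT\setminus\overline\Delta$, the three fixed rays of $f_c$ land at its two fixed points. They cannot all land together, since $f_c$ reverses orientation. Let $\cL$ be the set of those $c\in\cT\setminus\overline\Delta$ for which the rays at angles $1/3$ and $2/3$ land at a common point $\alpha$. By stability of rays landing at repelling points, $\cT\setminus\overline\Delta$ is the disjoint union of the relatively open sets $\cL$, $\omega\cL$, and $\omega^2\cL$.

Let $c\in\cL$. The rays at $\pm\alpha$ divide the plane into three closed regions: the sector $A_1$ with angles in $[1/3,2/3]$, the sector $A_2=-A_1$, and the strip $A_0\ni0$. The map $f_c$ sends $A_0$ onto $A_1$ with degree two, and $A_1$ homeomorphically onto $A_0\cup A_2$. Truncating $A_0$ by an equipotential and thickening it \cite{M00b}, we get a quadratic-like restriction $g_c$ of $f_c^{\circ2}$, which can locally be chosen continuously in $c$. Its filled Julia set consists of the points whose $f_c^{\circ2}$-orbit is bounded and stays in $A_0$. Its fixed points are $\alpha$, which has rotation number zero, and a point $z_c$ of the $2$-cycle. Let $\mu(c)$ be the multiplier of $z_c$. By (T1), $\mu\neq1$ on $\cL$. As $c\to\partial\Delta$, the $2$-cycle collapses and $\mu(c)\to1$.

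Let $\cB\subset\cL$ be the set where $g_c$ has a connected Julia set. This is the renormalization locus of the center $-1$. Its straightening map $\chi_*:\cB\to\cM\setminus\{1/4\}$ is injective, and its image contains all hyperbolic parameters \cite[\S4]{In}. It is continuous, since straightening of holomorphic quadratic-like maps is continuous \cite{DH,Mc96}. The preimages of tips will again be called tips.

For $j\geq1$, let $\cD_j$ be the set of $c\in\cL$ for which the $f_c^{\circ2}$-orbit of $0$ first leaves $A_0$ at time $j$. These sets are open in $\cT$, and they partition $\cL\setminus\cB$. A boundary point of $\cD_j$ in $\cL$ lies in $\cB$ and satisfies $f_c^{\circ2j}(0)=-\alpha$. It is therefore one of finitely many tips.

\begin{proposition}[Limbs]\label{limbs}
\begin{enumerate}
\item The map $\chi_*:\cB\to\cM\setminus\{1/4\}$ is a homeomorphism, and $\chi_*(c)\to1/4$ as $c\to\partial\Delta$.
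\item If $|\mu(c)|\leq1$, then $c\in\cB$, and $\chi_*(c)$ has a fixed point of multiplier $\mu(c)$.
\item The rest of $\cL$ is a disjoint union of sets $\cL_r^\circ$, indexed by rational $r\in(0,1)$. Each is open in $\cT$, and its relative boundary is the single point $x_r$ where $\mu=e^{2\pi ir}$. If $\cL_r=\cL_r^\circ\cup\{x_r\}$ and $\cB_r=\cB\cap\cL_r$, then $\chi_*(\cB_r)=\cM_r$.
\end{enumerate}
\end{proposition}
\begin{proof}
A quadratic-like map with a non-repelling cycle has a connected Julia set, and hybrid conjugacies preserve the multiplier of that cycle (see \cite{Nai} for the indifferent case). This proves (2).

Let $\cL_r^\circ$ be the set where $z_c$ is repelling with rotation number $r$ under $f_c^{\circ2}$. Here $r\neq0$, because the rays fixed by $f_c^{\circ2}$ land at fixed points of $f_c$. These sets are open by stability of rays. By (T4), a boundary point of $\cL_r^\circ$ lies in $\cL$ and has $\mu=e^{2\pi ir}$. By (2), there is at most one such point. Hybrid conjugacies preserve rotation numbers, so $\chi_*(\cB_r)\subset\cM_r$.

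Suppose that $c_n\in\cB_{r_n}$ tends to $\partial\Delta$. Then $\mu(c_n)\to1$, and (T4) gives $r_n\to0$ modulo $\Z$. Since the limbs of $\cM$ shrink, $\chi_*(c_n)\to1/4$. Together with (2), this shows that $\chi_*$ is a proper embedding in $\cM\setminus\{1/4\}$. Its image contains all centers, and hence contains $\partial\cM\setminus\{1/4\}$.

The set $\cT\setminus\cB_r$ is the disjoint union of the relatively open sets $\cT\setminus\cL_r$ and $\cD_j\cap\cL_r$. We call them the \emph{pieces} attached to $\cB_r$. The boundary of the first is $\{x_r\}$, and that of any other is a finite set of tips. A bounded component of $\C\setminus\cB_r$ would lie in $\cT$, hence in one piece, and would have finite boundary. This is absurd. So $\cB_r$ does not separate the plane, and neither does its homeomorphic image. That image contains $\partial\cM_r$, so it equals $\cM_r$.
\end{proof}

All these sets are saturated. \emph{From now on, the symbols $\cL,\cL_r,\cB,\cB_r,\cD_j,x_r$ and the words ``tip'' and ``piece'' refer to the preimages under $\chi$ in $X$}, unless we say otherwise. Likewise, $z_c$ is the corresponding fixed point of $f_c^{\circ2k}$, and $\mu(c)$ is its multiplier. Proposition~\ref{limbs} remains true with $X$, $H$, and $\xi=\chi_*\circ\chi$ in place of $\cT$, $\Delta$, and $\chi_*$. Indeed, along a convergent sequence in $\cL$ the hybrid conjugacies subconverge, and they pull the maps $g_{\chi(c)}$ back to convergent quadratic-like restrictions of $f_c^{\circ2k}$. So $z_c$ and $\xi$ are continuous, and the rest follows from Lemma~\ref{saturated} and its proof.

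The set $W=\{|\mu|<1\}$ is a component bifurcating from $H$. Let $\Gamma$ be the open arc $\{|\mu|=1\}$, and write $x_r$ for its point with $\mu=e^{2\pi ir}$, for any real $r\in(0,1)$. For rational $r$, we call $x_r$ a \emph{root}, and denote by $W_r\subset\cB_r$ the \emph{satellite} attached there. We write $c_r(t)$, $t\in\R/\Z$, for the point of $\partial W_r$ whose image under $\xi$ has internal angle $t$. Thus $c_r(0)=x_r$, and for $t\neq0$ the quadratic-like map at $c_r(t)$ has a cycle of multiplier $e^{2\pi it}$.

The three choices of $\chi$ give three such systems. We call the union $\cC$ of $\overline H$ and the three sets $\overline W$ the \emph{core} of $X$. Then $X\setminus\cC$ is the union of the sets $\cL_r^\circ$ of the three systems.

\section{Parabolic renormalization at a corner}\label{sec_horn}

We first single out the parabolic parameter that we are going to recover.

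\begin{lemma}[Corners]\label{corner}
As $r\to0$, the point $x_r$ converges to a simple parabolic parameter $c_*\in\partial H$ of index $1$.
\end{lemma}
\begin{proof}
The accumulation set is a connected subset of $\partial H$. For $c\in\Gamma$, the fixed points $z_c$ and $f_c^{\circ k}(z_c)$ of $f_c^{\circ2k}$ have multipliers $\mu$ and $\overline\mu$, so their indices add up to $2\re\frac1{1-\mu}=1$. If $c$ approached a cusp, a third fixed point would merge with them. Its index would tend to $\infty$, while the sum of the three indices stays bounded. So every accumulation point is simple parabolic with index $1$. By (T2), there are only finitely many such points.
\end{proof}

We call $c_*$ a \emph{corner}. Let $P$ be the polynomial $f_{c_*}^{\circ2k}$, translated so that the limit of $z_c$ is at the origin.

Let $G(z)=z+az^2+\cdots$ with $a\neq0$. We extend its attracting Fatou coordinate $\phi_G$ to the parabolic basin. We extend the inverse $\psi_G$ of its repelling Fatou coordinate by $\psi_G(w+1)=G(\psi_G(w))$ as far as this is defined. The domain of $\phi_G\circ\psi_G$ contains an upper and a lower half-plane. The \emph{horn map} $E:D\to\C$ is the restriction of $\phi_G\circ\psi_G$ to the component containing the upper one, normalized so that $E(w)-w\to0$ as $\im w\to+\infty$. In the coordinate $z=e^{2\pi iw}$ it becomes a map $\cR G$ tangent to the identity at $0$, the \emph{parabolic renormalization} of $G$.

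Since $P$ has index $1$, its Fatou coordinates have no logarithmic term. Up to additive constants, both have the same asymptotic expansion
\begin{equation}\label{formal}
\widehat\phi_P(z)=-\frac1{az}+\sum_{n\geq0}b_nz^n,\qquad \widehat\phi_P\circ P=\widehat\phi_P+1,
\end{equation}
in sectors of opening $3\pi/2$. We choose them so that $f_{c_*}^{\circ k}$ acts in both as $\iota(w)=\overline w+1/2$ \cite[Lemma~2.3]{HS}. The limits of $\phi_P(\psi_P(w))-w$ at the two ends are then equal and also complex conjugate. So they are real, and a real translation makes them zero. The two normalizations are therefore compatible.

\begin{lemma}[Covering Properties]\label{covering}
The maps $F_1=\cR P$ and $F_2=\cR F_1$ have non-zero second derivative at $0$. The horn maps $E_1:D_1\to\C$ of $P$ and $E_2:D_2\to\C$ of $F_1$ have the following properties.
\begin{enumerate}
\item $D_i$ is simply connected, and $\im w$ is bounded below on it.
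\item There is a set $S_i\subset\C$, consisting of two classes modulo $\Z$ for $i=1$ and of one class for $i=2$, over whose complement $E_i$ is a covering. If a disk contains one point of $S_i$, then every component of its preimage maps onto it properly, with degree at most two.
\item The closure of the postcritical set of $F_1$ does not meet the boundary of the domain of $F_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with $E_1$, where the argument is standard (compare \cite{BE}). The maximum principle, applied to the maps $\psi_P(\cdot+j)$, shows that $D_1$ is simply connected. It is invariant under integer translations. If it contained the lower half-plane too, it would be all of $\C$, and $\psi_P$ would be a bounded entire function. This proves (1).

Let $S_1+\Z=S_1$ consist of the classes of the points $\phi_P(z)$, where $z$ runs through the critical orbit in the immediate basin of $0$. There are two such classes, and $\iota$ interchanges them. Take $w\in D_1$ and a disk $B\ni E_1(w)$ with at most one point of $S_1$. For large $j$, lift $B+j$ to the attracting petal, and pull it back along the orbit $(\psi_P(w+n))_{n\leq j}$. The critical point of $f_{c_*}$ is not periodic, so at most one step is ramified, and it has degree two. The later inverse branches are bounded, omit $0$, and tend to $0$ at one point. So they tend to $0$ locally uniformly, through the repelling petal. Reading them in the repelling Fatou coordinate gives (2).

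The domain of $F_1$ is thus bounded and simply connected. Each attracting petal of $F_1$ attracts a critical value, since otherwise its inverse Fatou coordinate would extend to a bounded entire function. By (1), the open set $\iota(D_1)$ is disjoint from $D_1$. Hence at most one of the two critical values lies in the domain of $F_1$. It follows that there is a single petal, that one critical value is attracted to it, and that the other lies outside the closure of the domain. This proves (3) and $F_1''(0)\neq0$.

The first two paragraphs now apply to $F_1$ in place of $P$, with one simple, non-periodic critical value in the basin. So $F_2$ has one critical value, and hence one petal.
\end{proof}

The invariant that will be visible in the parameter plane is the multiplier of a fixed point in the family $e^{2\pi i\beta}F_2$. Put $\rho(z)=zF_2'(z)/F_2(z)$, so that $\rho(e^{2\pi iw})=E_2'(w)$. Then $\rho(0)=1$ and $\rho'(0)\neq0$. Let $\zeta(\rho)$ be the local inverse, and define $\beta(\rho)$ by
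$$e^{2\pi i\beta(\rho)}F_2(\zeta(\rho))=\zeta(\rho),\qquad\beta(1)=0.$$
The fixed point $\zeta(\rho)$ of $e^{2\pi i\beta(\rho)}F_2$ has multiplier $\rho$. Expanding at $0$, we find that $\beta'(1)=i/2\pi$, whatever $F_2$ is.

\begin{lemma}[The Multiplier Function]\label{beta}
The function $\beta$ extends holomorphically to a neighborhood of $\overline\D$. It determines $E_2$ near the upper end, up to conjugation by a translation.
\end{lemma}
\begin{proof}
We claim that $E_2''(w_0)\neq0$ whenever $|E_2'(w_0)|\leq1$. If $E_2'(w_0)=0$, this follows from Lemma~\ref{covering}(2). Otherwise, we follow Epstein's method \cite{Ep}. On $\C/\Z$, let $q_u=\pi^2dw^2/\sin^2\pi(w-u)$, and put $w_1=E_2(w_0)$. If $E_2''(w_0)=0$, then the local push-forward of $q_{w_0}$ has the same polar part as $q_{w_1}$. So $(E_2)_*q_{w_0}-q_{w_1}$ is integrable, and it is holomorphic off the critical value. On a thrice-punctured sphere, such a differential vanishes. Now integrate $|q_{w_1}|\leq(E_2)_*|q_{w_0}|$ outside the disk of radius $\epsilon$ about $w_1$. The preimage of this disk at $w_0$ is asymptotically round, with radius $\epsilon/|E_2'(w_0)|$. Letting $\epsilon\to0$, we obtain
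$$2\pi\log|E_2'(w_0)|\ \geq\int_{(\C\setminus D_2)/\Z}|q_{w_0}|\ >\ 0,$$
a contradiction.

Consequently, the continuation of $\zeta$ along a path in $\overline\D$ can fail only if the corresponding path $w(t)$ tends to $\partial D_2$ in $\C/\Z$, with $|E_2'(w(t))|\leq1$. By Koebe's theorem, a point with $|E_2'(w)|\leq1$ and $\operatorname{dist}(E_2(w),S_2)\geq1/4$ is at distance at least $1/16$ from $\partial D_2$. So the path eventually stays in one component of the preimage of a disk of radius $1/4$ about a point of $S_2$. By Lemma~\ref{covering}(2), this component is relatively compact in $D_2$, which is again a contradiction. The monodromy theorem gives the extension.

Finally, write $\zeta=e^{2\pi iw}$. Then $\beta=w-E_2(w)$ and $\rho=E_2'(w)$, so $dw=d\beta/(1-\rho)$. This determines $w(\rho)$ up to an additive constant, and then $E_2(w)=w-\beta$.
\end{proof}

We now pass from $E_2$ back to $P$. Consider a path in $\C$ whose imaginary part tends to $+\infty$ and whose real part is bounded. Its \emph{principal} lift under $E_i$ is the one given by the inverse branch near the upper end. The other lifts carry the information that we need.

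\begin{lemma}[Non-principal Lifts]\label{lifts}
Let $w(t)$ be a non-principal lift under $E_2$ of the path $it$, $t\geq t_1$. Then $w(t)$ converges to a point $w_*\in\C$, and there is a conformal germ $\lambda:(\C,w_*)\to(\C,0)$ such that $\lambda(w(t))$ eventually lies in the attracting sector of $P$ and
\begin{equation}\label{asymptotic}
\phi_P(\lambda(w(t)))=\frac{i}{2\pi}\log t+\mathrm{const}+O(t^{-1/2}).
\end{equation}
\end{lemma}
\begin{proof}
Let $G$ be $P$ or $F_1$, let $E$ be its horn map, and let $w(t)$ be a non-principal lift of any path as above. Let $\phi_G^{-1}$ be the inverse branch on an upper half-plane that tends to $0$. For large $t$, put
$$z_j(t)=\psi_G(w(t)+j),\qquad p_j(t)=\phi_G^{-1}(E(w(t))+j).$$
By uniqueness of lifts, $z_j$ and $p_j$ agree either everywhere or nowhere. They agree for large $j$. They do not agree for all $j$, since $w$ is not principal and $\psi_G$ is injective on a left half-plane. Fix the largest $j$ for which they differ. Then $G(z_j)=p_{j+1}\to0$, while $z_j$ stays away from $0$.

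Suppose that $z_j(t)$ converges to a point $z_*$ outside the closure of the postcritical set of $G$. Pulling back a small disk about $z_*$ along the orbit, as in Lemma~\ref{covering}, gives a branch of $\psi_G^{-1}$ near $z_*$ that sends $z_j(t)$ to $w(t)+j$. Hence $w(t)$ converges, and $\psi_G(\cdot+j)$ is conformal at the limit.

For $G=P$ the supposition holds, with $z_*\in P^{-1}(0)\setminus\{0\}$. So every non-principal lift $u(t)$ under $E_1$ converges to a point $u_*\in\partial D_1$. The germ $\lambda_1=\psi_P(\cdot+j+1):(\C,u_*)\to(\C,0)$ is conformal, and $\lambda_1(u(t))=\phi_P^{-1}(E_1(u(t))+j+1)$.

Now let $G=F_1$ and $E_2(w(t))=it$. Write $z_j(t)=e^{2\pi iu(t)}$. Since
$$e^{2\pi iE_1(u(t))}=p_{j+1}(t)=\frac{\mathrm{const}}{t}\Big(1+O\Big(\frac{\log t}{t}\Big)\Big),$$
the path $E_1(u(t))$ has the form of the right-hand side of \eqref{asymptotic}. Its lift $u$ is not principal, because $z_j$ stays away from $0$. So $z_j(t)$ converges to a boundary point of the domain of $F_1$, and the supposition holds by Lemma~\ref{covering}(3). We take $\lambda=\lambda_1\circ\frac1{2\pi i}\log\psi_{F_1}(\cdot+j)$.
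\end{proof}

In what follows, a tilde marks the objects associated with a second odd period component $\wt H$ and one of its three systems. Let $\sigma(w)=-\overline w$.

\begin{proposition}[Recovering the Germ]\label{germ}
If $\wt\beta=\beta$, then the germs of $P$ and $\wt P$ at $0$ are conformally conjugate. The identity $\wt\beta(\rho)=\sigma(\beta(\overline\rho))$ is impossible.
\end{proposition}
\begin{proof}
Suppose that $\wt\beta=\beta$. By Lemma~\ref{beta}, after translating both Fatou coordinates of $\wt F_1$, we have $\wt E_2=E_2$ near the upper end. The map $E_2$ is onto $\C$ and $D_2$ omits a half-plane, so its degree exceeds one. Hence the path $it$ has a non-principal lift $w(t)$. Join it to the upper end by a path in $D_2$ whose image avoids $S_2\cup\wt S_2$. Continuing the identity $\wt E_2^{-1}=E_2^{-1}$ along the image, we see that $w(t)$ is also a lift of $it$ under $\wt E_2$. It is bounded, so it is not principal for $\wt E_2$ either.

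Apply Lemma~\ref{lifts} to both maps, and put $\eta=\wt\lambda\circ\lambda^{-1}$ and $z(t)=\lambda(w(t))$. Then
$$\phi_{\wt P}(\eta(z(t)))=\phi_P(z(t))+C+O(t^{-1/2})$$
for a constant $C$. By \eqref{asymptotic}, $|z(t)|$ is comparable to $1/\log t$, so the error is smaller than every power of $|z(t)|$. Therefore $\widehat\phi_{\wt P}\circ\eta=\widehat\phi_P+C$ as formal series. By \eqref{formal}, $\eta\circ P=\wt P\circ\eta$ formally. Since $\eta$ converges, it is a conjugacy.

The function $\sigma(\beta(\overline\rho))$ is the multiplier function of $\sigma\circ E_2\circ\sigma$, and $\sigma$ fixes the path $it$. If this function equals $\wt\beta$, the same argument gives an anticonformal germ $\eta=\wt\lambda\circ\sigma\circ\lambda^{-1}$ with $\widehat\phi_{\wt P}\circ\eta=\sigma\circ\widehat\phi_P+C$. Now $\eta$ conjugates $P$ to $\wt P^{-1}$. It interchanges attracting and repelling petals and preserves the upper ends. Hence
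$$\wt E_1^{-1}(\sigma(w)+C_1)=\sigma(E_1(w))+C_2$$
near the upper end, for some constants $C_1$ and $C_2$. This identity continues along every path in $D_1$ that avoids a certain discrete set. By Lemma~\ref{covering}, the imaginary part of the left-hand side is bounded below, while that of the right-hand side is not.
\end{proof}

\section{Shapes of satellite components}\label{sec_shape}

In this section, we read off $\beta$ from the satellites that accumulate near the corner. We will use the following form of parabolic implosion twice in succession, as Shishikura did in \cite{Sh98}.

\begin{theorem}[Near-parabolic Renormalization \cite{Sh98,Sh00}]\label{implosion}
Let $G_0(z)=z+az^2+\cdots$ with $a\neq0$. Let $G$ be close to $G_0$ on a neighborhood of $0$, with $G(0)=0$ and $G'(0)=e^{2\pi i\tau}$, where $\tau\neq0$ is small and $|\arg\tau|<\pi/4$. Then the first return map of $G$ to its outgoing Ecalle cylinder, near the end corresponding to $0$, is a holomorphic map $\cR G$ defined on a fixed disk about $0$. It fixes $0$ with multiplier $e^{-2\pi i/\tau}$. With suitable normalizations, $\cR G$ and the Fatou coordinates depend continuously on $G$, and $e^{2\pi i/\tau}\cR G\to\cR G_0$ as $G\to G_0$.
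\end{theorem}

Let $U$ be a small compact neighborhood of $c_*$. For $c\in U$, let $\ind(c)$ be the sum of the indices of the fixed points of $f_c^{\circ2k}$ near the parabolic point, and put
$$y(c)=\pi(\ind(c)-1).$$
This function is continuous. By (T2), we may assume that on $\partial H\cap U$ it vanishes only at $c_*$, and is strictly monotone on either side of $c_*$. For $c\in\cL\cap U$ with $\mu(c)=e^{2\pi i\tau}$, we have $\ind(c)=2\re\frac1{1-\mu}$. So $y(c)<0$ precisely when $|\mu|>1$, and
\begin{equation}\label{height}
y(c)=-\im(1/\tau)+O(\tau).
\end{equation}
Let us write
$$r(m,n)=\cfrac{1}{n-\cfrac1m},\qquad c_{m,n}(t)=c_{r(m,n)}(t),\qquad Y(t)=\im\beta(e^{2\pi it}).$$
By Lemma~\ref{beta}, $Y$ is real-analytic and not identically zero.

\begin{proposition}[Heights along Satellites]\label{shape}
There is $t_0>0$ such that for $|t|\leq t_0$ we have $c_{m,n}(t)\to c_*$ as $m,n\to\infty$, and
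$$\lim_{m\to\infty}\ \limsup_{n\to\infty}\ \big|m^2\,y(c_{m,n}(t))-Y(t)\big|=0.$$
\end{proposition}
\begin{proof}
Fix a small $\delta>0$. Let $\cN_{m,n}$ be the set of $c\in\cL\cap U$ with $\mu(c)=e^{2\pi i\tau}$, where
$$\frac1\tau=n-\tau_1,\qquad\frac1{\tau_1}=m-\tau_2,\qquad|\tau_2|\leq\delta.$$
As $m,n\to\infty$, we have $\mu\to1$ and $y\to0$ on $\cN_{m,n}$. Since $\mu\neq1$ on $\cL$, these sets shrink to $c_*$.

Let $P_c$ be $f_c^{\circ2k}$, translated so that $z_c=0$. By Theorem~\ref{implosion}, $\cR P_c$ has multiplier $e^{2\pi i\tau_1}$ and tends to $F_1$. A second application shows that $\cR\cR P_c-e^{2\pi i\tau_2}F_2\to0$, uniformly in $c\in\cN_{m,n}$. By Rouch\'e's theorem, $\cR\cR P_c$ has exactly two fixed points in a small disk, counted with multiplicity. One is $0$, and the multiplier $\nu(c)$ of the other satisfies
\begin{equation}\label{nu}
\beta(\nu(c))-\tau_2\to0\quad\text{uniformly on }\cN_{m,n}.
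\end{equation}

The path $c_{m,n}(t)$ starts at a root, where $\tau_2=0$. This root lies in $\cN_{m,n}$ by Lemma~\ref{corner}. We claim that $\nu=e^{2\pi it}$ as long as the path stays in $\cN_{m,n}$. For $t\neq0$, the second fixed point of the return map corresponds to a cycle of $P_c$ with multiplier $\nu$. This cycle moves continuously, and it collapses to $0$ as $t\to0$. At the root, the parabolic point $0$ has a single cycle of petals, so only one cycle can collapse to it. This is the indifferent cycle of the parameters on $\partial W_{r(m,n)}$. The two cycles continue to coincide along the path, because the multiplier $e^{2\pi it}$ differs from $1$. This proves the claim.

Choose a small $t_0$ with $|\beta(e^{2\pi it})|<\delta/2$ for $|t|\leq t_0$. For large $m$ and $n$, \eqref{nu} shows that the path cannot reach $|\tau_2|=\delta$ while $|t|\leq t_0$. Nor can it reach $\partial U$. So it stays in $\cN_{m,n}$, and $\tau_2\to\beta(e^{2\pi it})$. Finally, \eqref{height} gives $y=|m-\tau_2|^{-2}\im\tau_2+O(1/n)$.
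\end{proof}

\begin{corollary}\label{no_shrink}
For every large $m$, the diameter of $W_{r(m,n)}$ is bounded away from zero as $n\to\infty$. The function $y$ is negative on exactly one side of $c_*$ in $\partial H$. The three sets $\overline\Gamma$ are disjoint closed arcs.
\end{corollary}
\begin{proof}
Fix $t\in(0,t_0]$ with $Y(t)\neq0$, and let $n\to\infty$. The root $c_{m,n}(0)$ tends to $c_*$. The limit points of $c_{m,n}(t)$ lie on $\partial H$ and have $y<0$, and they approach $c_*$ as $m\to\infty$. On the other hand, $c_*$ lies on the arc $\partial H\cap\partial W$, where $y\geq0$. This proves the first two statements, and shows that $c_*$ is an endpoint of that arc.

By complex conjugation, the same holds at the other end of $\Gamma$. The two ends are different. Otherwise $W$ would be a Jordan domain slit along $\partial H\cap\partial W$, and would meet $H$. Disjointness follows from (T2).
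\end{proof}

We denote by $J\subset\partial H$ any sufficiently short open arc that ends at $c_*$ and on which $y<0$. Both main theorems will follow from the next criterion.

\begin{theorem}[Rigidity Criterion]\label{criterion}
Let $\Phi:X\to\wt X$ be injective and continuous at every point of $J$, with $\Phi(J)\subset\partial\wt H$. Suppose that for every rational $r$ there is a sign $\epsilon_r$ such that $\Phi(c_r(t))=\wt c_r(\epsilon_rt)$ for all $t$. Then $H$ and $\wt H$ are symmetric.
\end{theorem}
\begin{proof}
For each $m$, choose a sign $\epsilon(m)$ that equals $\epsilon_{r(m,n)}$ for infinitely many $n$. Let $t>0$ be small, so that $Y(t)$ and $\wt Y(\pm t)$ are non-zero, and hence negative. Let $a_m(t)$ be a limit point of $c_{m,n}(t)$ along those $n$. For large $m$ it lies in $J$. By continuity and Proposition~\ref{shape}, we have $a_m(t)\to c_*$ and $\Phi(a_m(t))\to\wt c_*$, and
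\begin{equation}\label{compare}
m^2\,y(a_m(t))\to Y(t),\qquad m^2\,\wt y(\Phi(a_m(t)))-\wt Y(\epsilon(m)t)\to0.
\end{equation}
So, after shortening $J$, the map $\Phi$ takes it monotonically onto an arc $\wt J$. There is therefore an increasing function $h$ with $-\wt y\circ\Phi=h\circ(-y)$ on $J$.

We claim that $h(u)/u$ has a limit $\kappa>0$ as $u\to0$. Fix $t$, and arrange the numbers $-y(a_m(t))$ in decreasing order. By \eqref{compare}, the ratio of consecutive terms tends to $1$, and along this sequence $h(u)/u$ accumulates at most at the two positive numbers $\wt Y(\pm t)/Y(t)$. For consecutive terms $u\geq u'$, we have $h(u')/u'\leq(u/u')\,h(u)/u$. If the two numbers differ, the quotient is thus eventually unable to pass from the smaller to the larger. So it converges along the sequence, and the claim follows from the monotonicity of $h$.

Let $\epsilon$ be a sign that equals $\epsilon(m)$ infinitely often. Then \eqref{compare} gives $\wt Y(\epsilon t)=\kappa Y(t)$ for all small $t>0$, and hence for all $t$. A holomorphic function on $\overline\D$ is determined up to a real constant by its imaginary part on the circle. Both multiplier functions vanish at $1$ with derivative $i/2\pi$. Therefore $\kappa=1$, and $\wt\beta(\rho)$ equals $\beta(\rho)$ if $\epsilon=1$ and $\sigma(\beta(\overline\rho))$ if $\epsilon=-1$. By Proposition~\ref{germ}, the germs of $P$ and $\wt P$ are conformally conjugate.

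All points of an odd cycle lie on one cycle of the second iterate, so these are also the germs at the characteristic parabolic points. According to \cite[Theorem~1.4]{IM2}, two simple odd parabolic parameters whose characteristic parabolic germs are conformally conjugate differ by a symmetry of $\cT$. Thus a symmetry takes $c_*$ to $\wt c_*$. By (T2), it takes $H$ to $\wt H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_2}]
The bijection $\Phi=\chi_{\wt H}^{-1}\circ\chi_H$ maps $\partial H$ onto $\partial\wt H$, and it sends $c_r(t)$ to $\wt c_r(t)$ by definition. If it had only finitely many discontinuities on $\partial H$, we could choose $J$ to avoid them, and Theorem~\ref{criterion} would apply.
\end{proof}

\part{Arbitrary homeomorphisms}\label{part_two}

In this part, we show that a homeomorphism as in Theorem~\ref{main} satisfies the hypotheses of Theorem~\ref{criterion}.

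\section{Rotation numbers as topological invariants}\label{sec_rotation}

The \emph{order} of a point $x\in\cM$ is the number of components of $\cM\setminus\{x\}$. We need the following facts about $\cM$, none of which depends on local connectivity; see \cite{M00b,S1,S2}.

\begin{enumerate}
\item[(M1)] The limbs of a hyperbolic component are attached at rational internal angles, and their diameters tend to zero. A limb minus its root is connected. Every tip lies in wakes that meet $\cM$ in arbitrarily small sets. In particular, a tip is not a cut point, and it is not in the closure of an interior component.

\item[(M2)] A point of order $n\geq3$ is a Misiurewicz parameter whose critical orbit lands on a cycle with $n$ rays at each point. It therefore lies in the wake of a satellite whose rotation number has denominator $n$. The boundary of a non-hyperbolic interior component contains at most one cut point. (The closure of such a component lies in one fiber, at which at most two rays accumulate, whereas two rays land at each cut point.)

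\item[(M3)] Consider the baby Mandelbrot set based at a satellite with denominator $q$. Every tip in its wake is separated from its main component by the tuned image of a tip, which has order $q$.
\end{enumerate}

\begin{lemma}[Tips Determine Internal Angles]\label{angles}
Let $h:\cM_r\to\cM_{r'}$ be a homeomorphism that takes the root to the root and the tips onto the tips. Then $r$ and $r'$ have the same denominator. Moreover, $h$ maps the satellite at the root to the satellite at the root, and acts on internal angles by $t\mapsto t$ or by $t\mapsto-t$.
\end{lemma}
\begin{proof}
The satellite is the only interior component of $\cM_r$ whose closure contains the root. So $h$ preserves it, and takes its limbs to limbs. Let $x$ be the root of $\cM_r$ or of one of these limbs. Let $N(x)$ be the set of $n\geq3$ such that every tip in the limb rooted at $x$ is separated from $x$ by a point of order $n$. Then $N(h(x))=N(x)$. Let $q$ be the denominator of $r$. We claim that $N(x)=\{q\}\setminus\{2\}$ at the root of $\cM_r$, and that $N(x)=\{q,q'\}\setminus\{2\}$ at internal angle $p'/q'$.

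One inclusion is (M3). For the other, let $v$ be the tip whose angle has the smallest denominator in the wake rooted at $x$. If a point of order $n\geq3$ separates $v$ from $x$, then by (M2) this point, and hence $v$, lies in a satellite wake with denominator $n$. If that wake contains the wake rooted at $x$, then $n$ is in the stated set. Otherwise, its parent component has a wake $(.\overline{a},.\overline{b})$ contained in the wake rooted at $x$, where $a$ and $b$ are binary words of equal length. The angle of $v$ is then $.w1$, where $w$ is the longest common prefix of $a$ and $b$. This angle lies in the $1/2$-subwake $(.\overline{ab},.\overline{ba})$, contrary to $n\geq3$. The claim follows.

So the denominators agree. For each odd prime $\ell\neq q$, the circle homeomorphism induced by $h$ preserves the set of multiples of $1/\ell$. Since it fixes $0$, it is $\pm\mathrm{id}$.
\end{proof}

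\begin{lemma}\label{no_tips}
The complement of the set of tips in $\cM_r$ is connected.
\end{lemma}
\begin{proof}
Fix a center $a\in\cM_r$. For each tip in turn, remove an open wake that contains it but contains neither $a$ nor the root. Each step leaves a continuum. The intersection is a continuum without tips that joins $a$ to the root. The union of these continua over all $a$ is connected, and its closure contains $\partial\cM_r$. We may therefore add all boundary points other than tips, and then all interior components, without losing connectedness.
\end{proof}

To use Lemma~\ref{angles}, we have to recognize $\cB_r$ and its tips inside $X$. Let $\Omega$ be the interior component of $X$ containing $H$.

\begin{lemma}[Cut Points and Interior Components]\label{features}
\begin{enumerate}
\item $\overline\Omega=\cC$. The cut points of $X$ in $\cC$ are the roots, and the components of $X\setminus\{x_r\}$ are $\cL_r^\circ$ and $X\setminus\cL_r$.
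\item Suppose that the closure of an interior component other than $\Omega$ contains a point of $\cB_r$ that is not a tip. Then this component lies in $\cB_r$. If the point is $x_r$, the component is $W_r$.
\item The tips in $\cB_r$ are those cut points of $X$ in $\cB_r\setminus\{x_r\}$ that are not cut points of $\cB_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
A finite set does not disconnect a planar domain. So an interior component that meets a piece, or a set $\cL_r^\circ$, lies in the closure of that set. With (T2), this gives $\overline\Omega=\cC$ and (2).

Let $x\in\cB_r$, and let $Z$ be a non-empty open and closed subset of $X\setminus\{x\}$ that is disjoint from $\cB_r$. Since $X$ is a continuum, so is $Z\cup\{x\}$. By the boundary bumping theorem, a component of $Z$ accumulates at $x$. This component lies in one piece. Hence either $x$ is a tip, or $x=x_r$ and $Z\not\subset\cL_r$. It follows that $\cL_r^\circ$ is connected. It also follows that a cut point of $X$ in $\cB_r\setminus\{x_r\}$ is either a tip or a cut point of $\cB_r$. Conversely, for a tip $c$ the critical value of $f_{\chi(c)}$ is an iterated preimage of $\alpha$. So $c$ is a cut point of $X$ by Lemma~\ref{saturated}, and it is not a cut point of $\cB_r$ by (M1). This proves (3).

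Finally, $\overline\Omega$ minus a point is connected, and each $\cL_r$ is a continuum attached to it at $x_r$. This completes the proof of (1).
\end{proof}

The next lemma has no counterpart in the Mandelbrot set.

\begin{lemma}[Leaving $\cB$ Forces Odd Parabolics]\label{odd}
A connected subset of $\cL$ that meets $\cB$ and contains no odd parabolic parameter is contained in $\cB$.
\end{lemma}
\begin{proof}
We first take $X=\cT$ and $c\in\cD_j$, and construct two rays of odd period that land together at a point other than $\alpha$.

The sector $A_2$ contains no critical value of $f_c^{\circ(2j-1)}$. So the component $\Sigma\ni c$ of its preimage is a closed sector in the interior of $A_1$, with angles $[\frac13+2u,\frac23-2v]$ for some $u,v>0$. Let $g$ be the inverse branch of $f_c$ on $\C\setminus\Sigma$ that fixes $\alpha$. Its image $\Sigma'$ is the open sector with angles $(\frac13-u,\frac23+v)$. Let $Q$ be the part of the strip $\Sigma'\setminus\Sigma$ inside an equipotential. It contains the tails of the rays with angles in
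$$I_1=\left(\tfrac13-u,\tfrac13+2u\right)\quad\text{and}\quad I_2=\left(\tfrac23-2v,\tfrac23+v\right).$$
On these intervals $g$ acts as multiplication by $-1/2$ about $1/3$ and $2/3$. The ray pairs $\partial\Sigma$, $\partial\Sigma'$, $g(\partial\Sigma')$, and $g^{\circ2}(\partial\Sigma')$ are disjoint, since their landing points reach $\alpha$ at different times. Hence $g(Q)\subset Q$ and $g^{\circ2}(Q)\Subset Q$. It follows that $g^{\circ n}\to\alpha$ uniformly on $Q$.

The ray pair $g(\partial\Sigma')$ has one angle in $I_1$ and one in $I_2$. Its landing point $b\in Q$ is mapped to $\alpha$ by $f_c^{\circ(2j+2)}$, without passing through $0$. Let $h$ be the local inverse branch with $h(\alpha)=b$. For large $n$, the map $h_n=h\circ g^{\circ n}$ takes $Q$ into a small neighborhood of $b$. It contracts $I_1$ and $I_2$ into small neighborhoods of the two angles at $b$, in an order independent of $n$. So $h_n\circ h_{n+1}$ contracts each of $Q$, $I_1$, and $I_2$ into itself. It is an inverse branch of $f_c^{\circ N}$ with $N=4j+2n+5$. The rays at its fixed angles $\theta_1\in I_1$ and $\theta_2\in I_2$ land at its fixed point, which is close to $b$.

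Remove from $\cT$ the closed set of parameters with a parabolic cycle of period dividing $N$. In what remains, the rays at angles $\theta_1$ and $\theta_2$ land at repelling points. So the set where they land together and its complement are both open, and both are saturated. They do not land together for $f_{-1}$, where $\alpha$ is the only periodic point with more than one ray. Now $\cB$ is connected, and it contains no odd parabolic parameter: an odd cycle attracting the critical orbit would lie in $A_0\cap A_1$, whose only non-escaping point is $\alpha$. Thus the two open sets separate $c$ from $\cB$. By Lemma~\ref{saturated}, this separation pulls back to every $X$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec_proof}

Let $\Phi:X\to\wt X$ be a homeomorphism. The proof has three steps. We first show that $\Phi$ takes the core to the core, which is the only place where the hypothesis on $\Phi$ is used. We then show that it preserves the sets $\cB_r$, using the fact that satellites fail to shrink near odd period components. Finally, Lemma~\ref{angles} gives the internal angles. Let us note that by Lemma~\ref{saturated}, cut points of $\wt X$ are dense in the boundary of every even period component in $\wt X$ that does not bifurcate from an odd period one. Such a component is therefore an interior component of $\wt X$.

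\begin{lemma}[The Core is Preserved]\label{core}
If $\Phi(H)$ contains a hyperbolic parameter, then $\Phi(\cC)=\wt\cC$.
\end{lemma}
\begin{proof}
The interior component $\Phi(\Omega)$ contains a hyperbolic component. Cut points of $X$ are not dense in $\partial\Omega$, since the arc $J\subset\partial\Omega$ is disjoint from the closure of the set of roots. By the remark above and (T2), $\Phi(\Omega)$ must contain a component $H_2$ of odd period. Let us assume that $H_2\neq\wt H$.

Let $\Gamma_2\subset\partial W_2$ be one of the three arcs associated with $\cT(H_2)\subset\wt X$. Its roots are cut points of $\wt X$ lying in $\Phi(\cC)$. By Lemma~\ref{features}, $\Phi^{-1}$ takes them to roots, and takes their satellites to satellites. In particular, it maps $\overline{\Gamma_2}$ into one of the three arcs $\overline\Gamma$. The satellites fail to shrink at both ends of $\Gamma_2$ by Corollary~\ref{no_shrink}, whereas they do shrink near each point of $\Gamma$ by Proposition~\ref{limbs} and (M1). So ends go to ends, and $\Phi(\Gamma)=\Gamma_2$. Thus $\Phi$ maps the three arcs of $H$ onto the three arcs of $H_2$.

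The core $\wt\cC$ does not contain $H_2$, so $\Phi^{-1}(\wt\Omega)\neq\Omega$. Hence $\Phi^{-1}(\wt H)$ lies in some $\cL_r^\circ$. The point $x=\Phi(x_r)$ lies on an arc $\Gamma_2$, and it is the endpoint of a path in $\Phi(W_r)$. Follow the indifferent cycle of $f_x$ along this path. It is repelling close to $x$, because a nearby parameter at which it is not repelling is still renormalizable with the same combinatorics, and so lies in $\overline{W_2}$. Its rotation number is therefore constant along the end of the path. By (T4), the multiplier at $x$ is a root of unity.

So $x$ is a root of $\Gamma_2$, and by Lemma~\ref{features}(2) its satellite is $\Phi(W_r)$. This satellite and $\wt H$ both lie in the connected set $\Phi(\cL_r^\circ)$, which does not contain $x$. This contradicts Lemma~\ref{saturated}. Therefore $H_2=\wt H$ and $\Phi(\Omega)=\wt\Omega$.
\end{proof}

From now on we assume that $\Phi(\cC)=\wt\cC$. By Lemma~\ref{features}(1), $\Phi$ takes roots to roots and limbs to limbs. Fix one of the three systems in $X$. Then $\Phi(\overline\Gamma)$ is the closure of the arc $\wt\Gamma$ of one system in $\wt X$, and $\Phi(\cL_r)=\wt\cL_{r'}$ for a monotone bijection $r\mapsto r'$ of the rationals in $(0,1)$.

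\begin{lemma}[The Sets $\cB_r$ are Preserved]\label{preserved}
We have $\Phi(\cB_r)=\wt\cB_{r'}$, and $\Phi$ takes the tips onto the tips.
\end{lemma}
\begin{proof}
Suppose that $b\in\cB_r$ is not a tip and that $\Phi(b)$ is odd parabolic. Then $\Phi(b)\in\partial H_2$ for an odd period component $H_2\neq\wt H$. Let $\Omega_0$ be the preimage under $\Phi$ of the interior component containing $H_2$. By Lemma~\ref{features}(2), $\Omega_0\subset\cB_r$.

We apply Corollary~\ref{no_shrink} to $\cT(H_2)$ and pull back by $\Phi$. This gives interior components $\Omega_1,\Omega_2,\ldots$ of $X$, with diameters bounded away from zero, and distinct cut points $b_n\in\partial\Omega_0\cap\partial\Omega_n$ of $X$. By (M1), no $b_n$ is a tip. Discarding one of them if it equals $x_r$, we conclude from Lemma~\ref{features} that $\Omega_n\subset\cB_r$ and that $b_n$ is a cut point of $\cB_r$. By (M2), the interior component $\xi(\Omega_0)$ of $\cM$ is hyperbolic. All but at most one of the sets $\xi(\Omega_n)$ then lie in distinct limbs of it. So their diameters tend to zero, which contradicts the uniform continuity of $\xi^{-1}$ on $\cM_r$.

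Hence the image under $\Phi$ of $\cB_r$ minus its tips contains no odd parabolic parameter. This image is connected by Lemma~\ref{no_tips}, and it contains $\wt x_{r'}$. By Lemma~\ref{odd}, it lies in $\wt\cB_{r'}$. Taking closures, we get $\Phi(\cB_r)\subset\wt\cB_{r'}$. The same argument applies to $\Phi^{-1}$, so equality holds. The statement on tips follows from Lemma~\ref{features}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{core} and~\ref{preserved}, we can apply Lemma~\ref{angles} to each of the homeomorphisms $\wt\xi\circ\Phi\circ\xi^{-1}:\cM_r\to\cM_{r'}$. So the monotone bijection $r\mapsto r'$ preserves denominators, and it is either the identity or $r\mapsto1-r$. Replacing $\wt H$ by its complex conjugate if necessary, we may assume that it is the identity. By the same lemma, $\Phi(c_r(t))=\wt c_r(\epsilon_rt)$ for some signs $\epsilon_r$.

The arc $J$ lies in $\partial\cC$ and is disjoint from the three arcs $\overline\Gamma$. Its image has the corresponding properties in $\wt X$, so $\Phi(J)\subset\partial\wt H$. Theorem~\ref{criterion} now shows that $H$ and $\wt H$ are symmetric.
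\end{proof}

\begin{thebibliography}{LLMM18}

\bibitem[BBM18]{BBM}
A.~Bonifant, X.~Buff, and J.~Milnor.
\newblock Antipode preserving cubic maps: the Fjord theorem.
\newblock {\em Proc. London Math. Soc.}, 116:670--728, 2018.

\bibitem[BE02]{BE}
X.~Buff and A.~L. Epstein.
\newblock A parabolic Pommerenke--Levin--Yoccoz inequality.
\newblock {\em Fund. Math.}, 172:249--289, 2002.

\bibitem[BF99]{BF}
B.~Branner and N.~Fagella.
\newblock Homeomorphisms between limbs of the Mandelbrot set.
\newblock {\em J. Geom. Anal.}, 9:327--390, 1999.

\bibitem[CHRS89]{CHRS}
W.~D. Crowe, R.~Hasson, P.~J. Rippon, and P.~E.~D. Strain-Clark.
\newblock On the structure of the Mandelbar set.
\newblock {\em Nonlinearity}, 2:541--553, 1989.

\bibitem[DH85]{DH}
A.~Douady and J.~H. Hubbard.
\newblock On the dynamics of polynomial-like mappings.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup.}, 18:287--343, 1985.

\bibitem[Eps99]{Ep}
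A.~L. Epstein.
\newblock Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality.
\newblock Stony Brook IMS preprint, 1999.

\bibitem[HS14]{HS}
J.~H. Hubbard and D.~Schleicher.
\newblock Multicorns are not path connected.
\newblock In {\em Frontiers in Complex Dynamics}, pages 73--102. Princeton University Press, 2014.

\bibitem[Hub93]{Hu}
J.~H. Hubbard.
\newblock Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz.
\newblock In {\em Topological Methods in Modern Mathematics}, pages 467--511. Publish or Perish, 1993.

\bibitem[IK12]{IKi}
H.~Inou and J.~Kiwi.
\newblock Combinatorics and topology of straightening maps, I: compactness and bijectivity.
\newblock {\em Adv. Math.}, 231:2666--2733, 2012.

\bibitem[IK22]{IKa}
H.~Inou and T.~Kawahira.
\newblock Accessible hyperbolic components in anti-holomorphic dynamics.
\newblock arXiv:2203.12156.

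\bibitem[IM21]{IM1}
H.~Inou and S.~Mukherjee.
\newblock Discontinuity of straightening in anti-holomorphic dynamics: I.
\newblock {\em Trans. Amer. Math. Soc.}, 374, 2021. arXiv:1605.08061.

\bibitem[IM22]{IM2}
H.~Inou and S.~Mukherjee.
\newblock Discontinuity of straightening in anti-holomorphic dynamics: II.
\newblock {\em Int. Math. Res. Not.}, 2022. arXiv:2010.01129.

\bibitem[Ino14]{In}
H.~Inou.
\newblock Self-similarity for the tricorn.
\newblock arXiv:1411.3081.

\bibitem[LLMM18]{LLMM}
S.-Y. Lee, M.~Lyubich, N.~G. Makarov, and S.~Mukherjee.
\newblock Schwarz reflections and the Tricorn.
\newblock arXiv:1812.01573.

\bibitem[LM17]{LM}
R.~Lodge and S.~Mukherjee.
\newblock Invisible tricorns in real slices of rational maps.
\newblock arXiv:1710.05071.

\bibitem[McM96]{Mc96}
C.~T. McMullen.
\newblock {\em Renormalization and 3-Manifolds which Fiber over the Circle}.
\newblock Princeton University Press, 1996.

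\bibitem[Mil92]{M92}
J.~Milnor.
\newblock Remarks on iterated cubic maps.
\newblock {\em Experiment. Math.}, 1:5--24, 1992.

\bibitem[Mil00a]{M00a}
J.~Milnor.
\newblock On rational maps with two critical points.
\newblock {\em Experiment. Math.}, 9, 2000.

\bibitem[Mil00b]{M00b}
J.~Milnor.
\newblock Periodic orbits, external rays and the Mandelbrot set: an expository account.
\newblock {\em Ast\'erisque}, 261:277--333, 2000.

\bibitem[MNS17]{MNS}
S.~Mukherjee, S.~Nakane, and D.~Schleicher.
\newblock On multicorns and unicorns II: bifurcations in spaces of antiholomorphic polynomials.
\newblock {\em Ergodic Theory Dynam. Systems}, 37:859--899, 2017.

\bibitem[Nai83]{Nai}
V.~A. Naishul.
\newblock Topological invariants of analytic and area preserving mappings and their applications to analytic differential equations in $\mathbb{C}^2$ and $\mathbb{CP}^2$.
\newblock {\em Trans. Moscow Math. Soc.}, 42:239--250, 1983.

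\bibitem[Nak93]{Na}
S.~Nakane.
\newblock Connectedness of the tricorn.
\newblock {\em Ergodic Theory Dynam. Systems}, 13:349--356, 1993.

\bibitem[Sch99a]{S1}
D.~Schleicher.
\newblock On fibers and local connectivity of Mandelbrot and Multibrot sets.
\newblock arXiv:math/9902155.

\bibitem[Sch99b]{S2}
D.~Schleicher.
\newblock On fibers and renormalization of Julia sets and Multibrot sets.
\newblock arXiv:math/9902156.

\bibitem[Shi98]{Sh98}
M.~Shishikura.
\newblock The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets.
\newblock {\em Ann. of Math.}, 147:225--267, 1998.

\bibitem[Shi00]{Sh00}
M.~Shishikura.
\newblock Bifurcation of parabolic fixed points.
\newblock In {\em The Mandelbrot Set, Theme and Variations}, pages 325--363. Cambridge University Press, 2000.

\bibitem[SW21]{SW}
W.~Shen and Y.~Wang.
\newblock Primitive tuning via quasiconformal surgery.
\newblock {\em Israel J. Math.}, 245, 2021. arXiv:2010.05199.

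\end{thebibliography}
\end{document}
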